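\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath, amssymb, amsthm, enumerate, fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Ham}{\operatorname{Ham}}

\title{Integral formality for the Hamiltonian group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $M$ be a closed symplectic $2n$-manifold whose minimal Chern number exceeds $2n$, for instance a symplectic Calabi--Yau. We prove that the full group of Hamiltonian diffeomorphisms acts homotopically trivially on the integral chains of $M$. Every Hamiltonian fibration with fiber $M$ therefore splits additively and canonically, over any base and with no prime inverted. This gives an integral form of Deligne's degeneration theorem for simply connected families of Calabi--Yau manifolds and of hypersurfaces of large degree. For monotone $M$, we obtain the splitting in every characteristic in which quantum cohomology is even and separable. The main idea is to evaluate an open-closed map on a Hochschild complex, made acyclic by discarding the morphisms of positive degree.
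\end{abstract}
\maketitle

\section{Introduction}

We fix a closed, connected symplectic manifold $(M,\omega)$ of dimension $2n>0$ and write $G=\Ham(M,\omega)$. The minimal Chern number $N$ is the positive generator of $c_1(\pi_2M)\subset\Z$, with $N=\infty$ if this group is zero. A \emph{Hamiltonian fibration} is a bundle $P\to B$ with fiber $M$ and structure group $G$, over a connected CW complex.

\subsection{Formality and splitting.}
Kirwan's equivariant formality theorem \cite[Proposition 5.8]{Kirwan} has the following refinement, due to Pomerleano and Teleman.

\begin{thm*}[{\cite[Theorem 1.4]{PT}}]
Let a compact connected Lie group $K$ act on $M$ in a Hamiltonian way, and let $\ell_K$ be the product of its torsion primes. The action of $K$ on $MU[\ell_K^{-1}]\wedge M_+$ is trivializable.
\end{thm*}

\noindent
Lalonde and McDuff \cite{LM} asked whether formality persists, rationally, when $K$ is replaced by the infinite-dimensional group $G$. The integral statement is false in general, already for projective spaces. We prove it for a large class of fibers.

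\begin{thm}\label{thm:main}
Suppose that $N>2n$; this includes the case where $c_1$ vanishes on $\pi_2(M)$. There is a preferred homotopy class of $H\Z$-linear equivalences of bundles of spectra over $BG$,
\[
(H\Z\wedge M_+)\times_G EG\;\simeq\;(H\Z\wedge M_+)\times BG .
\]
Consequently, for every Hamiltonian fibration $P\to B$,
\[
C_*(P;\Z)\simeq C_*(B;\Z)\otimes C_*(M;\Z),
\]
and $H^*(P;A)\to H^*(M;A)$ is a canonically split surjection for every abelian group $A$.
\end{thm}

\noindent
There is no condition on the base, or on the torsion in the cohomology of base or fiber. Hard Lefschetz is not assumed, and it often fails modulo $p$ even for projective fibers. The next consequence is therefore out of reach of the argument of Blanchard and Deligne \cite{Blanchard, Deligne}.

\begin{cor}\label{cor:alg}
Let $f:X\to B$ be a smooth projective morphism of complex manifolds, with connected fibers $X_b$ of dimension $n$ and simply connected base. Suppose that the class $c_1(X_b)\in H^2(X_b;\Z)/\mathrm{torsion}$ is zero, or is divisible by an integer greater than $2n$. Then
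\[
Rf_*\Z\;\cong\;\bigoplus\nolimits_i H^i(X_b;\Z)[-i].
\]
\end{cor}

\noindent
This covers all Calabi--Yau and hyperk\"ahler families, and families of hypersurfaces of degree at least $3n+3$ in $\CP^{n+1}$. For a general base, it applies on the universal cover.

\subsection{Monotone fibers.}
When $c_1$ is a positive multiple of $\omega$ on $\pi_2(M)$, torsion primes do occur. Quantum cohomology controls them. Let $\Lambda_k$ be the Novikov field over a field $k$.

\begin{thm}\label{thm:separable}
Suppose that $M$ is monotone, and that $QH^*(M;\Lambda_k)$ is evenly graded and separable over $\Lambda_k$. Then the conclusions of Theorem~\ref{thm:main} hold with $k$ in place of $\Z$.
\end{thm}

\noindent
If the hypothesis holds over $\mathbb{Q}$, it holds in all but finitely many characteristics. For $\CP^n$ it excludes exactly the primes dividing $n+1$, which are the torsion primes of $PU(n+1)$.

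\subsection{Earlier work and method.}
Splitting over $S^2$ was proved rationally in \cite{LMP, McDuff}, using Seidel's representation \cite{Seidel97}, and integrally by Abouzaid, McLean and Smith \cite{AMS}. Later integral or mod $p$ results restrict the structure group \cite{BP, PT}, or restrict the base, for instance to a stably rational variety \cite{BPX}. Over arbitrary bases, rational splitting holds for hard Lefschetz fibers \cite{Blanchard} and in some further cases \cite{LM}. If $M$ is a $K(\pi,1)$, the fibration is even homotopically trivial \cite{Kedra}. Related Lagrangian results, over spheres and tori, are in \cite{HLL, Porcelli}.

The holomorphic curve proofs above use spheres in the base. We use small discs instead, one family for each simplex $\sigma\subset B$, and close them up to spheres by a trivial bundle on the opposite hemisphere. The resulting Floer complexes form an $A_\infty$-category $\cF_\sigma$. Its Hochschild chains act as correspondences from $P|_\sigma$ to $M$. The task is to choose such chains coherently over $B$. When $N>2n$, the non-positively graded part of $\cF_\sigma$ has the Hochschild homology of a point, in the range that matters, and acyclic carriers make the choice for us.

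Attaching Fukaya categories to the simplices of the base is an idea of Savelyev \cite{Savelyev}; see also Oh and Tanaka \cite{OT}. The open-closed map is a standard construction \cite{Abouzaid}. Floer theory for Hamiltonian bundles over surfaces is developed in \cite{Seidel97, Lalonde}. What we add is the doubling construction and the acyclicity argument. No virtual techniques are used.

\subsection{Limitations and counterexamples.}
\begin{enumerate}\itemsep0ex
\item We do not answer the question of \cite{LM} for arbitrary fibers. We also leave open the range $n+2\le N\le 2n$, and the case of a general projective fiber with nef canonical class.
\item Unlike the theorem of \cite{PT}, ours concern ordinary homology only.
\item The splittings are additive. We make no claim about products.
\end{enumerate}

The first example shows that some bound on $N$ is necessary, and that Theorem~\ref{thm:separable} is sharp for projective spaces of dimension $p-1$.

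\begin{ex}\label{ex:brauer}
Let $p$ be a prime and $B=S^2\cup_p e^3$. The generator of $\pi_2BPU(p)=\Z/p$ extends over $B$ and defines a $\CP^{p-1}$-bundle. The hyperplane class transgresses to a generator of $H^3(B;\Z)=\Z/p$, so the bundle splits neither over $\Z$ nor over $\Z/p$. Here $N=n+1$.
\end{ex}

The second shows that it is not enough to assume that $M$ is not uniruled.

\begin{ex}
Embed the fibers $Z_b$ of the last bundle anticanonically in a fixed large projective space. Regard that space as the exceptional divisor in $Y$, the blow-up of an abelian variety at a point. The blow-ups of $Y$ along the $Z_b$ form a Hamiltonian fibration over $B$, with non-uniruled projective fiber. By the blow-up formula, the bundle of complexes $C^*(Z_b)[-2]$ is a summand of its fiberwise cochains. So the fibration does not split modulo $p$.
\end{ex}

\section{Quick review of Floer theory in Hamiltonian bundles}\label{sec:review}

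We treat both theorems at once, with the following conventions.
\begin{enumerate}[(I)]
\item $N>2n$. The coefficient ring is $k=\Z$, and we set $m=2n+1$.
\item $M$ is monotone. The coefficient ring $k$ is a field, and we set $m=\infty$.
\end{enumerate}
Let $\Lambda$ be the ring of series $\sum a_iq^{\lambda_i}$, with $a_i\in k$ and real exponents $\lambda_i\to\infty$. Fix a Morse--Smale pair on $M$. Let $CM_*$ be its Morse complex over $k$, and put $CM^j=CM_{2n-j}$. In both cases $M$ satisfies the semipositivity condition of \cite{Seidel97}. The classical theory of \cite{HS, PSS} and \cite[Chapter 12]{MS} therefore applies.

\subsection{Counting sections.}
Let $S$ be a punctured sphere with cylindrical ends, each declared an input or an output. Let $E\to S$ be a $G$-bundle with fiber $M$, pulled back from a circle on each end. A \emph{perturbation datum} consists of a Hamiltonian connection and a family of compatible almost complex structures on the fibers, both pulled back from the circle on each end. It makes $E$ almost complex. We count holomorphic sections $s$ that converge to horizontal sections over the circles.

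Each section has weight $q^{\int s^*\Omega}$, where $\Omega$ is the normalized coupling form. The exponent is locally constant in families with fixed data on the ends, and is additive under gluing. It differs from the energy of $s$ by a curvature term, which is bounded in compact families. Our counts will thus converge in $\Lambda$.

\subsection{Floer complexes.}
A $G$-bundle $E\to S^1$ is trivial, since $G$ is connected. The orbits of Hamiltonian loops are contractible \cite{LM}. Hence a section that is null-homotopic in one trivialization is so in all of them; we call it \emph{contractible}.

A \emph{Floer datum} on $E$ is a connection with non-degenerate holonomy, together with generic fiberwise almost complex structures. The complex $CF(E)$ is the free $\Lambda$-module on the contractible horizontal sections $x$, each twisted by its orientation line \cite{FH}. Since all our domains have genus zero, no other orbits appear when curves break.

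A trivialization $\tau$ gives Conley--Zehnder degrees $|x|\in\Z/2N$, where $\Z/2N$ means $\Z$ if $N=\infty$. Modulo $2N$, the index of a section with inputs $x_i$ is $|y|-\sum|x_i|$ if it has one output $y$, and $2n-\sum|x_i|$ if it has none.

\subsection{Some key facts.}\label{sec:facts}
We use the following results of \cite{PSS}; see also \cite[Chapter 12]{MS}.
\begin{enumerate}\itemsep1ex
\item Each trivialization $\tau$ gives a degree-preserving chain homotopy equivalence
\[
\mathrm{PSS}_\tau:CM^*\otimes\Lambda\longrightarrow CF(E).
\]
Its homotopy inverse counts sections over a plane with one input, evaluated at a marked point. We write $e_\tau=\mathrm{PSS}_\tau(1)$.
\item Trivialize a bundle over the pair of pants, translation-invariantly on the ends. The three PSS maps then identify the product defined by counting sections with the quantum product.
\item Take the trivial bundle over a sphere with one input and two marked points. Insert $e_\tau$ at the input, constrain one marked point to a cycle, and evaluate at the other. The result is the natural map $H_*(M;k)\to H_*(M;\Lambda)$. Indeed, it is quantum multiplication by $1$.
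\end{enumerate}

\begin{lem}\label{lem:grading}
The parity of $|x|$ does not depend on $\tau$. In case \textup{(I)}, neither does $|x|$.
\end{lem}

\begin{proof}
Changing $\tau$ by a loop in $G$ shifts all degrees by one even residue $\delta$. It is twice the vertical Chern number of any section of the bundle over $S^2$ clutched by the loop. By \S\ref{sec:facts}.1, in either grading the cohomology is supported in the residues $0,\dots,2n$, and is non-zero at both extremes. Thus $\delta$ and $\delta+2n$ both lie in this range. If $2N>4n$, this forces $\delta=0$.
\end{proof}

We shall use families of domains parametrized by associahedra and cyclohedra. Perturbation data are chosen by induction on the dimension, consistently with gluing, as in \cite[Section 9]{SeidelBook}.

\begin{lem}\label{lem:bubbles}
Consider such families of dimension at most $m$, with generic data and generic incidence conditions at the marked points. The moduli spaces of expected dimension $0$ and $1$ are regular, and are compact below each energy bound up to breaking of codimension one. No sphere bubbles occur in their limits.
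\end{lem}

\begin{proof}
First, no fiber contains a holomorphic sphere of negative Chern number. In case (II) this follows from monotonicity. In case (I), such a sphere has $c_1\le-2n-1$. The almost complex structures form a family of dimension at most $m+2=2n+3$. Simple spheres of that Chern number then have expected dimension at most
\[
(2n+2c_1-6)+(2n+3)<0,
\]
and do not occur.

The rest is the usual semipositive argument \cite{HS}, \cite[Chapters 6 and 12]{MS}. Given a limit with bubbles, replace the spheres by the underlying simple ones. Discard the superfluous spheres, keeping at least one, and keeping enough to connect the section to the limiting positions of the marked points. All Chern numbers are non-negative, so these \emph{simple configurations} form manifolds whose dimension is at least two less than expected. They are therefore absent in our range. Broken curves without bubbles are handled by regularity of their components and by gluing.
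\end{proof}

\section{The Floer category of a simplex}\label{sec:category}

The group $G$ is a separable Fr\'echet manifold, so $BG$ has the homotopy type of a countable simplicial complex. Let $B$ be any connected countable simplicial complex and $\pi:P\to B$ a Hamiltonian fibration. Write $P_\sigma$ for the part over a closed simplex $\sigma$.

By induction over the simplices, we make each $P_\sigma$ smooth and give it a connection, compatibly with faces; compare \cite[\S2.1]{LM}. For each vertex $v$, choose an identification $\phi_v:M\to P_v$ belonging to the $G$-structure. No relation between the various $\phi_v$ is imposed.

\subsection{Labelled discs.}
A \emph{word} is a sequence $(v_0,\dots,v_d)$ of vertices, repetitions allowed, that spans a simplex. Let $D$ be a disc with $d+1$ boundary punctures, whose boundary arcs carry these labels in cyclic order. The puncture between $v_{i-1}$ and $v_i$ is an input of type $(v_{i-1},v_i)$. For the last puncture there are two options.
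\begin{enumerate}[(a)]\itemsep0ex
\item It is an output of type $(v_0,v_d)$. For $d\ge2$, these discs form a space $\mathcal R^d$ of dimension $d-2$, compactified by the associahedron.
\item It is an input of type $(v_d,v_0)$, and $D$ carries an interior marked point $z$. For $d\ge0$, these discs form a space $\mathcal C^d$ of dimension $d$, compactified by the cyclohedron.
\end{enumerate}
We use $\mathcal R^d$ for $d\le m+1$ and $\mathcal C^d$ for $d\le m$, with consistent strip-like ends.

Fix a smooth function $\beta:[0,1]\to[0,1]$, equal to $0$ near $0$ and to $1$ near $1$. For each word and each modulus $\rho$, choose a map $u_\rho$ from $D$ to the simplex spanned by the word, depending smoothly on $\rho$, so that:
\begin{itemize}\itemsep0ex
\item $u_\rho=v_i$ near the arc labelled $v_i$;
\item $u_\rho(s,t)=(1-\beta(t))v+\beta(t)w$ on an end of type $(v,w)$;
\item near the boundary of the moduli space, $u_\rho$ is glued from the maps chosen for the components.
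\end{itemize}
Such maps exist by induction on the dimension of the moduli space, because simplices are convex.

\subsection{Doubling.}
The double $S=D\cup\overline D$ is a punctured sphere, and the strip-like ends double to cylindrical ends. Define a bundle $E_\rho\to S$ by
\[
E_\rho|_D=u_\rho^*P,\qquad E_\rho|_{\overline D}=\overline D\times M,
\]
glued by $\phi_{v_i}$ along the arc labelled $v_i$. On an end of type $(v,w)$, it is pulled back from a bundle $E_{vw}\to S^1$ that depends only on $(v,w)$. Note that $E_{vv}$ has a tautological trivialization, and so does $E_\rho$ for a constant word.

Choose a Floer datum on each $E_{vw}$, and generic consistent perturbation data on all the $E_\rho$. Set $\cF(v,w)=CF(E_{vw})$. Let $\mu^1$ be the Floer differential, and let
\[
\mu^d:\cF(v_{d-1},v_d)\otimes\dots\otimes\cF(v_0,v_1)\longrightarrow\cF(v_0,v_d),\qquad 2\le d\le m+1,
\]
count rigid sections over $\mathcal R^d$. It has degree $2-d$.

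By Lemma~\ref{lem:bubbles}, the ends of the one-dimensional moduli spaces give the $A_\infty$ relations with at most $m+1$ inputs. The signs come from the orientations of the associahedra and the Koszul rule, exactly as in \cite[Section 12]{SeidelBook}. We write $\cF_\sigma$ for the resulting category on the vertices of $\sigma$. All choices were attached to words, so the faces of $\sigma$ give full subcategories. Let $e_v\in\cF(v,v)$ be the cocycle $e_\tau$ of the tautological trivialization.

\begin{lem}\label{lem:category}
The cohomology category of $\cF_\sigma$ has identities $[e_v]$, and $\operatorname{End}(v)\cong QH^*(M;\Lambda)$. For every trivialization $\tau$ of $E_{vw}$, the class $[e_\tau]$ is an isomorphism from $v$ to $w$.
\end{lem}

\begin{proof}
The statement on $\operatorname{End}(v)$ is \S\ref{sec:facts}.2, applied to the constant word. In particular, $[e_v]$ is idempotent.

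A trivialization over one end of a pair of pants extends over the whole surface, since $G$ is connected. Extend $\tau$ in this way. By \S\ref{sec:facts}.2, composition with $[e_\tau]$ on either side becomes multiplication by $1$, so it is bijective. A bijective idempotent operator is the identity, so the $[e_v]$ are identities. The $[e_\tau]$ are then invertible.
\end{proof}

\section{The open-closed pairing}\label{sec:pairing}

Consider the Hochschild complex
\begin{equation}\label{eq:CC}
CC(\cF_\sigma)=\bigoplus_{0\le d\le m}\ \bigoplus_{v_0,\dots,v_d\in\sigma}\cF(v_d,v_0)\otimes\cF(v_{d-1},v_d)\otimes\dots\otimes\cF(v_0,v_1),
\end{equation}
with tensor products over $\Lambda$. A tensor $\mathbf x$ of generators $x_i$ has homological degree $d-\sum|x_i|$. The differential applies the operations $\mu^j$ to cyclically consecutive entries. It does not raise $d$, and only involves $j\le m+1$, so it is defined and squares to zero. In this section we only use the grading by parity.

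\subsection{Incidence conditions.}
For $\rho\in\mathcal C^d$, the sphere $S$ has two marked points, $z\in D$ and $\bar z\in\overline D$. The fiber of $E_\rho$ at $z$ is the fiber of $P$ over $u_\rho(z)$, and the fiber at $\bar z$ is $M$. If the word lies in $\sigma$, parallel transport along straight segments defines
\[
\kappa_\rho:P_\sigma\longrightarrow P_{u_\rho(z)}.
\]
This is compatible with faces of $\sigma$. It extends to the boundary of the cyclohedron, where it is determined by the component carrying $z$.

Take a generator $\mathbf x$ of \eqref{eq:CC}, a smooth singular simplex $c:\Delta^j\to P_\sigma$, and a critical point $a\in M$ with ascending manifold $W(a)$. Let $\mathcal M(\mathbf x,c,a)$ be the space of triples $(\rho,y,s)$, where $\rho\in\mathcal C^d$, $y\in\Delta^j$, and $s$ is a holomorphic section of $E_\rho$ with inputs $\mathbf x$, such that
\begin{equation}\label{eq:incidence}
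s(z)=\kappa_\rho(c(y)),\qquad s(\bar z)\in W(a).
\end{equation}
Its expected dimension is $j+d-\sum|x_i|-\operatorname{ind}a$, modulo $2N$.

We take the perturbation data generic with respect to the second condition. Call $c$ \emph{transverse} if, for $c$ and all its faces, the first condition is also cut out transversally. This is required on all spaces of sections and of simple configurations, for all words lying in a common simplex with $\pi(c)$. These are countably many conditions.

Moving $c$ along the fibers of $P$ moves $\kappa_\rho(c(y))$ submersively. By Sard's theorem, smooth simplices can thus be deformed to transverse ones, along the fibers and compatibly with faces. From now on, $C_*(P_\sigma)$ denotes the complex of transverse simplices, with coefficients in $k$; it computes $H_*(P_\sigma;k)$. Let $C_*(P)$ be the sum of these subcomplexes. It computes $H_*(P;k)$, by Mayer--Vietoris.

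\subsection{The pairing.}
Counting the rigid points of $\mathcal M(\mathbf x,c,a)$, with signs and weights, defines
\[
\Phi_\sigma:CC(\cF_\sigma)\otimes_k C_*(P_\sigma)\longrightarrow CM_*\otimes\Lambda .
\]
Dropping $c$ and the first condition in \eqref{eq:incidence} defines
\[
OC_\sigma:CC(\cF_\sigma)\longrightarrow CM_*\otimes\Lambda .
\]

\begin{prop}\label{prop:pairing}
The maps $\Phi_\sigma$ and $OC_\sigma$ are even chain maps, strictly compatible with inclusions of faces. For a vertex $v$, identify $P_v$ with $M$ by $\phi_v$. Then:
\begin{enumerate}\itemsep0ex
\item $c\mapsto\Phi_v(e_v\otimes c)$ induces the natural map $H_*(M;k)\to H_*(M;\Lambda)$;
\item on $\cF(v,v)$, the map $OC_v$ is a homotopy inverse to the PSS map.
\end{enumerate}
\end{prop}

\begin{proof}
Compatibility holds because the moduli spaces depend on $\mathbf x$, $c$ and $a$, but not on $\sigma$. By Lemma~\ref{lem:bubbles}, a one-dimensional moduli space has four kinds of ends.
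\begin{itemize}\itemsep0ex
\item A Floer trajectory breaks off at an input.
\item The modulus $\rho$ reaches a facet of the cyclohedron. Two or more cyclically consecutive inputs, possibly all of them, then lie on a component of type (a).
\item The point $y$ reaches a facet of $\Delta^j$.
\item A Morse trajectory breaks off $W(a)$.
\end{itemize}
The first two give the Hochschild differential, with the signs of the usual open-closed map \cite[Section 5]{Abouzaid}. The third gives $\partial c$, and the fourth gives the Morse differential. So both maps are chain maps.

For the word $(v)$, the bundle is trivial, $\mathcal C^0$ is a point, and $\kappa$ is the identity on $P_v$. The two assertions are then \S\ref{sec:facts}.3 and \S\ref{sec:facts}.1.
\end{proof}

\section{Integral formality}\label{sec:formality}

To turn $\Phi$ into a map $C_*(P)\to CM_*$, we must supply Hochschild chains coherently. We isolate what is needed.

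A \emph{carrier system} consists of complexes $K_\sigma$ of $\Lambda$-modules, functorial for inclusions of faces, and natural chain maps
\[
\iota:K_\sigma\to CC(\cF_\sigma),\qquad \epsilon:K_\sigma\to\Lambda,
\]
subject to two conditions.
\begin{enumerate}\itemsep0ex
\item For each vertex $v$, there is a cycle $h_v\in K_v$ of degree $0$, with $\iota(h_v)=e_v$ and $\epsilon(h_v)=1$.
\item In case (I), $K_\sigma$ is graded by the non-negative integers, and $\ker\epsilon$ has no homology in degrees below $m$. In case (II), $K_\sigma$ is graded by parity, and $\ker\epsilon$ is acyclic.
\end{enumerate}

\begin{prop}\label{prop:retraction}
A carrier system gives a chain map $r:C_*(P)\to CM_*$ whose restriction to a fiber induces the identity on $H_*(M;k)$. The homotopy class of $r$ does not depend on the choices made in this proof.
\end{prop}

\begin{proof}
For a transverse simplex $c$, let $\sigma(c)$ be the smallest simplex of $B$ containing $\pi(c)$. For $\dim c\le 2n+1$, we construct elements
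\[
\theta(c)\in K_{\sigma(c)}\otimes_kC_*(P_{\sigma(c)})
\]
of the same degree as $c$, such that
\begin{equation}\label{eq:theta}
(\epsilon\otimes1)\,\theta(c)=1\otimes c,\qquad \partial\theta(c)=\theta(\partial c).
\end{equation}
The second equation makes sense because the faces of $c$ lie over faces of $\sigma(c)$.

If $c$ lies over a vertex $v$, set $\theta(c)=h_v\otimes c$. Otherwise, proceed by induction on $\dim c$, and put $\sigma=\sigma(c)$. The element $\theta_0=h_v\otimes c$, for any vertex $v$ of $\sigma$, satisfies the first equation. The difference $\partial\theta_0-\theta(\partial c)$ is a cycle in $(\ker\epsilon)\otimes C_*(P_\sigma)$, of degree at most $2n$. By condition (2) and the K\"unneth formula, it bounds there. Subtracting a primitive from $\theta_0$ gives $\theta(c)$.

By Proposition~\ref{prop:pairing}, the formula
\[
\tilde r(c)=\Phi_{\sigma(c)}\big((\iota\otimes1)\,\theta(c)\big)\in CM_*\otimes\Lambda
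\]
satisfies $\partial\tilde r(c)=\tilde r(\partial c)$ for $\dim c\le2n+1$. Let $r(c)$ be the coefficient of $q^0$ in the component of $\tilde r(c)$ of Morse index $\dim c$, and set $r(c)=0$ for $\dim c>2n$. The Morse differential lowers the index by one and does not involve $q$, and $CM_*$ vanishes above degree $2n$. Hence $r$ is a chain map in all degrees. Over a vertex, $\tilde r(c)=\Phi_v(e_v\otimes c)$. So $r$ induces the identity on the homology of that fiber, by Proposition~\ref{prop:pairing}.1.

Finally, the difference of two solutions of \eqref{eq:theta} takes values in the complexes $(\ker\epsilon)\otimes C_*(P_\sigma)$. The same induction produces a null-homotopy of it for $\dim c\le2n$, with values in the same complexes. The resulting maps $r$ are thus homotopic.
\end{proof}

The hypothesis $N>2n$ supplies a carrier system.

\begin{lem}[Acyclicity]\label{lem:acyclic}
In case \textup{(I)}, the Floer data determine a carrier system.
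\end{lem}

\noindent
We first deduce the theorem and its corollary, and then prove the lemma.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take for $P\to B$ the universal fibration, and let $r$ be given by Lemma~\ref{lem:acyclic} and Proposition~\ref{prop:retraction}. Its restriction to a fiber is a quasi-isomorphism of free complexes, hence a homotopy equivalence. Composing $r$ with the inverse gives a homotopy retraction $C_*(P)\to C_*(M)$.

The spectrum $H\Z\wedge P_+$ is the homotopy colimit over $B$ of the bundle with fibers $H\Z\wedge (P_b)_+$. By adjunction, the retraction is the same as an $H\Z$-linear map from this bundle to the constant one with fiber $H\Z\wedge M_+$. It is an equivalence on one fiber, and hence on all. Pulling back along a classifying map and taking homotopy colimits gives the statements about an arbitrary Hamiltonian fibration.

It remains to see that the class of $r$ is independent of the geometric choices. These are the simplicial model of $BG$, the smooth structures and connections, the $\phi_v$ and $u_\rho$, and the Floer and perturbation data. Each was chosen by induction over simplices or words, so choices made over a subcomplex extend.

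Place two sets of choices at the ends of a triangulated mapping cylinder, and extend them over it. The map $r$ for the cylinder restricts at each end, up to homotopy, to the map defined there. This uses the last assertion of Proposition~\ref{prop:retraction}. Since the inclusions of the two ends are homotopic, the two classes agree. A change of Morse data composes $\Phi$ with the continuation map, up to a homotopy compatible with faces, and so does not affect the retraction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:alg}]
A relatively ample class has a closed representative that is K\"ahler on the fibers. This makes $f$ a symplectic fibration whose fiber class extends to $X$. Over a simply connected base, its structure group reduces to $G$ \cite[\S2.1]{LM}. The assumption on $c_1$ gives $N>2n$.

By Theorem~\ref{thm:main}, $Rf_*\Z$ is the constant complex $C^*(X_b;\Z)$. Every complex of abelian groups is equivalent to the sum of its shifted cohomology groups.
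\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:acyclic}]
By Lemma~\ref{lem:grading}, each $\cF(v,w)$ is canonically graded by $\Z/2N$. If $N$ is finite, we unroll it to a $2N$-periodic complex graded by $\Z$. Define a subcomplex by
\[
\cA^j(v,w)=\begin{cases}\cF^j(v,w),& j<0,\\ \ker\big(\mu^1:\cF^0(v,w)\to\cF^1(v,w)\big),& j=0,\\ 0,& j>0.\end{cases}
\]
The operation $\mu^d$ has degree $2-d$, and $\mu^2$ takes pairs of cocycles to cocycles. So the $\cA(v,w)$ are closed under all operations, and form categories $\cA_\sigma$.

Let $K_\sigma=CC(\cA_\sigma)$, defined as in \eqref{eq:CC}. It is graded by the non-negative integers. Forgetting the integer degrees gives $\iota:K_\sigma\to CC(\cF_\sigma)$.

Let $\mathcal H_\sigma$ be the linear category with morphism spaces $H^0\cF(v,w)$. For degree reasons, the projection $\cA_\sigma\to\mathcal H_\sigma$ is a strict functor. It induces a surjective chain map
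\begin{equation}\label{eq:proj}
K_\sigma\longrightarrow CC(\mathcal H_\sigma).
\end{equation}
We claim that its kernel has no homology in degrees at most $m$.

Truncation preserves chain homotopy equivalences. By \S\ref{sec:facts}.1,
\[
\cA(v,w)\;\simeq\;\Lambda\ \oplus\ \bigoplus\nolimits_{i\ge1}(CM^*\otimes\Lambda)[2Ni],
\]
where the first summand is $H^0$, generated by $[e_\tau]$. The other summands are absent if $N=\infty$. Otherwise they lie in cohomological degrees at most $2n-2N\le-m-1$. A tensor product of such complexes is therefore homotopy equivalent to the sum of $\Lambda$ and a complex in homological degrees greater than $m$. Filter the kernel of \eqref{eq:proj} by the length $d$. No graded piece has homology in degrees at most $m$, which proves the claim.

By Lemma~\ref{lem:category}, all objects of $\mathcal H_\sigma$ are isomorphic, with endomorphism ring $\Lambda$. Choose isomorphisms from one object to all the others. They trivialize the morphism spaces, compatibly with composition. The complex $CC(\mathcal H_\sigma)$ then has one generator for each word $(v_0,\dots,v_d)$ in $\sigma$ with $d\le m$, and its differential is the alternating sum of the deletions of a letter. This is the complex of ordered chains on a simplex, cut off above degree $m$. Its homology is $\Lambda$ in degree $0$, and vanishes in degrees strictly between $0$ and $m$.

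The augmentation sends the identity of every object to $1$. It is thus independent of the chosen isomorphisms, and natural in $\sigma$. Let $\epsilon$ be its composite with \eqref{eq:proj}, and set $h_v=e_v$. Both conditions for a carrier system hold.
\end{proof}

\begin{rem}
The isomorphisms $[e_\tau]$ need not compose consistently over all of $B$. Their failure to do so is measured by Seidel's representation \cite{Seidel97}, which in case (I) takes scalar values. Scalars act trivially on Hochschild homology by conjugation, and this is why no obstruction appears. In Example~\ref{ex:brauer}, the Seidel element is not a scalar, and no carrier system can exist.
\end{rem}

\section{Separable quantum cohomology}

In case (II) we cannot truncate. Instead, the open-closed map identifies the whole Hochschild complex with a constant one.

\begin{lem}\label{lem:OC}
Under the assumptions of Theorem~\ref{thm:separable}, each $OC_\sigma$ is a quasi-isomorphism.
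\end{lem}

\begin{proof}
Put $R=QH^*(M;\Lambda)$, and filter $CC(\cF_\sigma)$ by length. This filtration is increasing, exhaustive and bounded below, so its spectral sequence converges. Since $\Lambda$ is a field, the first page is the Hochschild complex of the cohomology category.

By Lemma~\ref{lem:category} and Morita invariance, the second page is $HH_*(R/\Lambda)$. The algebra $R$ is commutative and separable, so this is $R$, concentrated in length zero \cite[Chapter 1]{Loday}. Hence the inclusion $\cF(v,v)\to CC(\cF_\sigma)$ is a quasi-isomorphism for any vertex $v$ of $\sigma$. Its composite with $OC_\sigma$ is one as well, by Proposition~\ref{prop:pairing}.2.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:separable}]
Let $[M]\in CM_{2n}$ be the fundamental cycle. Let $K_\sigma$ consist of the triples
\[
(\mathbf x,\lambda,\eta)\in CC(\cF_\sigma)\oplus\Lambda\oplus(CM_*\otimes\Lambda),
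\]
with the parity of the last summand reversed, and with differential
\[
\partial(\mathbf x,\lambda,\eta)=\big(\partial\mathbf x,\ 0,\ OC_\sigma(\mathbf x)-\lambda[M]-\partial\eta\big).
\]
Let $\iota$ and $\epsilon$ be the first two projections. The kernel of $\epsilon$ is a shift of the cone of $OC_\sigma$, so it is acyclic by Lemma~\ref{lem:OC}.

By Proposition~\ref{prop:pairing}.2, we have $OC_v(e_v)=[M]+\partial\eta_v$ for some $\eta_v$. Set $h_v=(e_v,1,\eta_v)$. This gives a carrier system. Proposition~\ref{prop:retraction} provides the retraction, and the proof of Theorem~\ref{thm:main} applies with $k$ in place of $\Z$.
\end{proof}

\end{document}
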